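\documentclass[12pt]{article}
\usepackage{amsthm, amsmath, amssymb, enumerate}
\usepackage{fullpage}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\BA}{\mathbb{A}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\BM}{\mathbb{M}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CP}{\mathcal{P}}
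\newcommand{\CQ}{\mathcal{Q}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Fal}{\mathrm{Fal}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\HT}{\mathrm{HT}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\ol}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\lra}{\longrightarrow}

\begin{document}
\title{Modular Heights of Hilbert Modular Varieties\\ and Quaternionic Shimura Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

\section{Introduction}

This paper determines the modular heights of Hilbert modular varieties and quaternionic Shimura varieties, over every totally real field and in every dimension. The formulas are exact: no prime is inverted, and both cusps and primes of bad reduction are included.

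Let $X$ be a variety of dimension $n$ over a number field $K$, and let $\ol\CL$ be a hermitian line bundle, with generic fiber $L$, on a projective model of $X$ over $O_K$. The \emph{height} of $X$ is
$$
h_{\ol\CL}(X)=\frac{\wh\deg(\hat c_1(\ol\CL)^{n+1})}{(n+1)\,[K:\QQ]\,\deg(L^n)}.
$$
Suppose that $X$ carries an abelian scheme $A$ of relative dimension $d$. After an alteration, $A$ extends to a semi-abelian scheme over a projective model. Its Hodge bundle $\lambda$ has the \emph{Faltings metric}
$$
\|\alpha\|_\Fal^2=(2\pi)^{-d}\Big|\int_{A_x(\CC)}\alpha\wedge\bar\alpha\Big|.
$$
The number $h_\Fal(X)=h_{\bar\lambda}(X)$ does not depend on the alteration or on the model. If $X$ is not proper, it is taken in the sense of Burgos--Kramer--K\"uhn \cite{BKK}.

Let $F$ be a totally real field of degree $g$ and discriminant $d_F$. Our first two results are as follows.

\begin{thm}\label{hilbert}
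Let $X$ be a connected Hilbert modular variety for $F$, parametrizing abelian varieties of dimension $g$ with an action of $O_F$. Then
$$
h_\Fal(X)=-\frac13\frac{\zeta_F'(-1)}{\zeta_F(-1)}-\frac g6\frac{\zeta'(-1)}{\zeta(-1)}-\frac g4-\frac16\log d_F.
$$
\end{thm}

\begin{thm}\label{twisted}
Let $B$ be a totally indefinite division quaternion algebra over $F$, with discriminant $d_B$ and maximal order $O_B$. Let $X$ be a connected Shimura variety parametrizing abelian varieties of dimension $2g$ with an action of $O_B$. Then
$$
h_\Fal(X)=-\frac23\frac{\zeta_F'(-1)}{\zeta_F(-1)}-\frac g3\frac{\zeta'(-1)}{\zeta(-1)}-\frac g2-\frac13\log d_F
+\sum_{\fp\mid d_B}\frac{N\fp+1}{4(N\fp-1)}\log N\fp.
$$
\end{thm}

Now let $B$ be a division quaternion algebra over $F$ whose set $\Sigma\subset\Hom(F,\ol\QQ)$ of split real places has any cardinality $n\ge1$. Let $X=\Gamma\backslash\mathfrak H^\Sigma$, where $\mathfrak H$ is the upper half plane and $\Gamma$ is a neat congruence subgroup of the norm one group of $B$. Choose a CM extension $E/F$ inside $B$. By Shimura's construction, $X$ carries a polarized abelian scheme over $\ol\QQ$ with an action of $O_E$ and with rational homology $B$.

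Extend each $\sigma\in\Sigma$ to $E$. On a suitable model, the integral de Rham bundle $\CH$ gives a bundle $\CH_\sigma=\CH\otimes_{O_E\otimes\CO,\sigma}\CO$ of rank two, with a saturated Hodge line $\CF_\sigma$. Put
$$
\CL_\sigma=\CF_\sigma\otimes(\CH_\sigma/\CF_\sigma)^{-1},\qquad \CL=\bigotimes_{\sigma\in\Sigma}\CL_\sigma.
$$
The Kodaira--Spencer map identifies the generic fiber of $\CL$ with the canonical bundle of $X$, and the Hodge metric with the Petersson metric $\|dz_\sigma\|=2\,\mathrm{Im}(z_\sigma)$.

For a locally constant function $a$ on $\Gal(\ol\QQ/\QQ)$, put
$$
Z(a,s)=\sum_\chi\langle a,\chi\rangle\frac{L'(\chi,s)}{L(\chi,s)},
$$
where $\chi$ runs through the irreducible Artin characters and $L(\chi,s)$ has no Gamma factors.

\begin{thm}\label{quaternionic}
Put $a_\Sigma(\gamma)=\#(\Sigma\cap\gamma\Sigma)$. Then, for all choices made above,
$$
h_{\ol\CL}(X)=-\frac{2n}{3g}\frac{\zeta_F'(-1)}{\zeta_F(-1)}-\frac13Z(a_\Sigma,-1)-\frac n2.
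$$
\end{thm}

The function $Z(a_\Sigma,s)$ need not be a combination of logarithmic derivatives of Dedekind zeta functions and Dirichlet $L$-functions. For example, let $F$ be a quintic field with dihedral Galois closure, and let $n=2$. Then the two characters of degree two occur with the different coefficients $(3\pm\sqrt5)/10$.

For $F=\QQ$, Theorem \ref{hilbert} is due to Bost and K\"uhn \cite{Kuh}, and Theorem \ref{twisted} to Kudla--Rapoport--Yang \cite{KRY}. For real quadratic fields of prime discriminant, Theorem \ref{hilbert} agrees with Bruinier--Burgos--K\"uhn \cite[Theorem B]{BBK}. Yuan \cite{Yu1} computed the modular height of every quaternionic Shimura curve, and in \cite{Yu2} compared it with the formulas over $\QQ$. For $n=1$, the value in Theorem \ref{quaternionic} is his value divided by $g$, without the terms at $d_B$. Those terms are absent because $\CL$ is not the dualizing sheaf at $d_B$.

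In higher dimension, Guo \cite{Gu1} extended the Kodaira--Spencer computation of \cite{Yu2}, and Freixas--Sankaran \cite{FS} computed arithmetic Chern numbers of twisted Hilbert modular surfaces. The volume formulas of \cite{BBK,Hor,BH,Gu2} rest on special divisors, which the varieties above do not have in general. Our key relation, Theorem \ref{key}, is a numerical form in degree two of a conjecture of Maillot--R\"ossler \cite{MR1,MR2}. They proved the cases of their conjecture involving Dirichlet characters and abelian schemes, away from finitely many primes.

The proof uses neither special divisors nor a Riemann--Roch theorem. At each prime $p\le y$ we replace the de Rham lattices by lattices defined by the Hodge--Tate period map. This changes $\ol\CL_\sigma^2$ by Euler factors and Artin conductors. After the change, the Hodge bundle is nef up to a small error. As $y\to\infty$, the Hodge index theorem forces the square of $\ol\CL_\sigma$ to be a multiple of its geometric class. The multiple is the same for all families, and we read it off from one Shimura curve over $\QQ$.

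Several ideas come from earlier work. Colmez \cite{Col} found that valuations of $p$-adic periods of CM abelian varieties are Euler factors and conductors. Lattices defined by the Hodge--Tate map appear in \cite{PS,PST}, and the filtrations at ramified primes are those of \cite{PR}. Gross \cite{Gro} transported a period formula along a unitary Shimura variety. Over function fields, related volume formulas are due to Feng--Yun--Zhang \cite{FYZ}.

\begin{remark}
The method needs $n\ge1$ and does not prove Colmez's conjecture. In Theorem \ref{quaternionic}, we do not compare $\CL$ with the dualizing sheaf of a particular model at bad primes.
\end{remark}

We state the key relation in \S\ref{sec families}. The local computation is in \S\ref{sec local}, and the positivity argument is in \S\ref{sec positivity}. In \S\ref{sec comparison} we compare different families and prove the key relation. The three theorems are deduced in \S\ref{sec heights}.

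\section{Families of abelian varieties}\label{sec families}

This section fixes the integral structures and states the relation from which all the formulas follow.

\subsection{Models and lattices}

Varieties are defined over $\ol\QQ$, and a number field $K$ of definition is enlarged whenever convenient. A \emph{model} of $X$ is a normal projective flat $O_K$-scheme $\CX$ whose generic fiber compactifies an alteration of $X$. We divide intersection numbers by the degree of the alteration, and arithmetic ones also by $[K:\QQ]$. Thus a model may always be replaced by one dominating it.

Line bundles are written additively. A real number $c$ also denotes the pull-back of a hermitian $\QQ$-line bundle of degree $c$ on $\mathrm{Spec}\,O_K$; such a class is called \emph{constant}. For a place $v\mid p$, we normalize $v(p)=1$ and write $\CX_v$ for the part of $\mathrm{div}(p)$ above $v$. It is the constant $n_v\log p$, where $n_v=[K_v:\QQ_p]/[K:\QQ]$.

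Let $E$ be either $F$ or a CM quadratic extension of $F$, and put $I=\Hom(E,\ol\QQ)$. A \emph{family} is a polarized abelian scheme $A\to X$ with an action of $O_E$, on which the Rosati involution is complex conjugation. We consider two types.
\begin{itemize}
\item[(C)] $X$ is smooth, connected and projective, and $A$ extends to an abelian scheme $\CA$ over a model $\CX$.
\item[(H)] $E=F\ne\QQ$, and $A$ is the universal scheme over a connected Hilbert modular variety.
\end{itemize}
In type (H), we take a model over which $A$ extends to a semi-abelian scheme $\CA$; it exists by \cite{Del}. Let $\CU\subset\CX$ be the open set where $\CA$ is abelian. The fibers over its complement, the \emph{boundary}, are tori.

The families of Theorems \ref{twisted} and \ref{quaternionic} have type (C). Indeed, consider the rational character group of the toric part of a reduction. It vanishes if $B$ has a definite real place. Otherwise it is a $B$-module of dimension at most $2g$ over $\QQ$, so it vanishes again.

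For $\sigma\in I$, the $\sigma$-part of the Hodge filtration of $H^1_{\rm dR}(A/X)$ is a sequence
$$
0\lra W_\sigma\lra H_\sigma\lra Q_\sigma\lra0.
$$
The ranks $(r_\sigma,s_\sigma)$ of $W_\sigma$ and $Q_\sigma$ form the \emph{signature}, and $r_\sigma+s_\sigma$ is the \emph{rank} of the family. All these bundles have Hodge metrics.

Let $\Omega$ be the sheaf of invariant differentials of $\CA$. The de Rham bundle $\CH$ on $\CU$ is locally free over $O_E\otimes\CO_\CU$. We define $\CH_\sigma$ as in the introduction and put $\CF_\sigma=\CH_\sigma\cap W_\sigma$. For $S\subset I$, put $\Omega[S]=\Omega\cap\bigoplus_{\tau\in S}W_\tau$. After a modification of the model, all $\Omega[S]$ are subbundles. For $\sigma\notin S$ we obtain lattices in $W_\sigma$:
$$
\CW_\sigma^S=\Omega[S\cup\{\sigma\}]/\Omega[S],\qquad \CW_\sigma=\CW_\sigma^{I\setminus\{\sigma\}}.
$$
Note that $\CW_\sigma$ is a quotient of $\Omega$.

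For $\tau\neq\sigma$, let $\fd_{\sigma\tau}\subset O_K$ be the ideal generated by all $\sigma(a)-\tau(a)$ with $a\in O_E$. The product of these ideals over $\tau\ne\sigma$ is generated by $\sigma(\fd_E)$, where $\fd_E$ is the different. Put
$$
\delta_{\sigma\tau}=\frac{\log N(\fd_{\sigma\tau})}{[K:\QQ]},\qquad
\delta=\sum_{\tau\ne\sigma}\delta_{\sigma\tau}=\frac{\log d_E}{[E:\QQ]}.
$$
The $\sigma$-eigensheaf of $\CH$ maps onto $\sigma(\fd_E)\CH_\sigma$. Hence $\CW_\sigma^\emptyset=\sigma(\fd_E)\CF_\sigma$.

In type (H), the polarization module identifies $\wedge^2_{O_F\otimes\CO}\CH$ with a constant module \cite{DP}. So $\det\ol\CH_\sigma$ is constant on $\CU$, and we extend it to $\CX$ as a constant class. Near the boundary, $\Omega$ is invertible over $O_F\otimes\CO$, so the lattices $\CW^S_\sigma$ differ there by constant ideals. A torus over a normal variety splits over a finite cover. Hence $\CW_\sigma^S$ is torsion on the normalization of any boundary subvariety of a fiber of $\CX$.

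\subsection{Metrics at the cusps}\label{sec cusps}

Consider type (H). We may assume that the generic fiber $\ol X$ of our initial model is smooth, with normal crossing boundary. Let $g_\partial\ge0$ be a Green function of the boundary.

We describe a metric by its local weight $-\log\|\cdot\|$. Let $w$ be the weight of the Hodge metric on $W_\sigma$, and let $w_0$ be a smooth weight. In the usual frame at a cusp, $w=-\frac12\log\mathrm{Im}(z_\sigma)$ up to a constant. Thus $w$ is plurisubharmonic, and
\begin{equation}\label{growth}
w-w_0\ge-O(\log(2+g_\partial)),\qquad w-w_0\to-\infty\ \text{ at the boundary}.
\end{equation}

After adding an ample hermitian bundle, such a metric has finite energy. Its arithmetic intersection numbers are the limits of those of the continuous weights $\max(w,w_0-R)$ as $R\to\infty$, and they agree with those of \cite{BKK}; see \cite[\S4]{BF}. Mixed energies of semipositive metrics are monotone in each variable. So the limit can be taken one factor at a time. For the same reason, we may use any continuous weights between $w$ and $\max(w,w_0-R)$ whose curvatures have a common lower bound.

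\subsection{The key relation}

Assume that the family has rank two. Let $\Sigma$ be the set of embeddings of $F$ above which the signature is $(1,1)$. For $\sigma\in I$ above $\Sigma$, put $L_\sigma=W_\sigma-Q_\sigma$; for other $\sigma$, put $L_\sigma=0$. The class $L_\sigma$ depends only on $\sigma|_F$, and it is numerically equivalent to $2\det W_\sigma$. For $\sigma$ above $\Sigma$ and $S\not\ni\sigma$, define
\begin{equation}\label{def L}
\ol\CL_\sigma^S=2\ol\CW_\sigma^S-\det\ol\CH_\sigma+2\delta-\sum_{\tau\in S}r_\tau\delta_{\sigma\tau}.
\end{equation}
For $S=\emptyset$ this is the class of the bundle $\ol\CL_\sigma$ of the introduction.

For two embeddings $\sigma,\tau$ of a number field, let $a_{\sigma\tau}$ be the characteristic function of $\{\gamma:\gamma\sigma=\tau\}$.

\begin{thm}\label{key}
There is an absolute constant $\kappa$ with the following property. Take a family of rank two with $\dim X=n\ge1$, and a product $\ol D=\ol D_1\cdots\ol D_{n-1}$ of hermitian line bundles on a model. In type (H), assume that each $\ol D_j$ is of the form $\ol\CL_\tau^{S'}$. Then
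$$
(\ol\CL_\sigma^S)^2\cdot\ol D
=2\Big(\kappa L_\sigma-\sum_{\tau\in\Sigma}Z(a_{\tau,\sigma|_F},-1)L_\tau+\sum_{\tau\in S}\delta_{\sigma\tau}L_\tau\Big)\cdot D.
$$
\end{thm}

We will see in \S\ref{sec constant} that $\kappa=-1/2$.

\section{Hodge--Tate lattices}\label{sec local}

Here we define new lattices at a prime $p$ and compute their effect on intersection numbers. The family has arbitrary rank until \S\ref{sec sum}.

\subsection{Dieudonn\'e modules}

Let $\CU^+$ be the normalization of $\CU$ in an algebraic closure of its function field. Fix a place $v\mid p$ of $\ol\QQ$. Take the ring of $\CU^+$ over an affine open set of $\CU$, localize it at $v$, and let $R$ be the $p$-adic completion. Then $R$ is a $p$-torsion-free perfectoid $O_{\CC_p}$-algebra. The constructions below are functorial in $R$, so they glue.

Put $\BA=W(R^\flat)$, with its Frobenius $\varphi$ and its map $\theta:\BA\to R$. Choose $\epsilon=(1,\zeta_p,\zeta_{p^2},\dots)$ and put $t=[\epsilon^{1/p}]-1$. Then $\xi=\varphi(t)/t$ generates $\ker\theta$.

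We use the contravariant prismatic Dieudonn\'e functor; see \cite[Theorem 17.5.2]{SW} and \cite[\S4]{AL}. It commutes with base change. It attaches to $\CA[p^\infty]$ a finite projective $\BA$-module $\BM$ with an injective Frobenius, such that $\xi\BM\subset\varphi(\BM)\subset\BM$ and
\begin{equation}\label{dieudonne}
\varphi(\BM)/\xi\varphi(\BM)=\CH_R,\qquad \xi\BM/\xi\varphi(\BM)=\Omega_R.
\end{equation}
In particular $\BM/\varphi(\BM)\simeq\Omega_R$, and $\BM/\xi\BM$ is an extension of $\Omega_R$ by $\CH_R/\Omega_R$. The functor takes the map $\QQ_p/\ZZ_p\to\mu_{p^\infty}$ given by $\epsilon$ to the inclusion $t\BA\subset\BA$.

The Tate module $T=T_pA$ is constant on $\CU^+$. Put $\Lambda=T^\vee$, and identify it with $T_pA^t$ by means of $\epsilon$. The maps $T\otimes\QQ_p/\ZZ_p\to\CA[p^\infty]\to T\otimes\mu_{p^\infty}$ give Frobenius-equivariant inclusions
\begin{equation}\label{etale}
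t(\Lambda\otimes\BA)\subset\BM\subset\Lambda\otimes\BA.
\end{equation}
View $u\in\Lambda$ as a map $\CA[p^\infty]\to\mu_{p^\infty}$, and put $\HT(u)=u^*(dz/z)$. By functoriality, the image of $tu$ in $\Omega_R$ is $\HT(u)$, up to a fixed unit.

The ring $\BB=O_E\otimes\BA$ is a product of rings $\BB_\rho$, indexed by the homomorphisms $\rho:O_E\to\ol\BF_p$. For $\tau\in I$, write $\bar\tau$ for its reduction at $v$, and let $\pi$ be a uniformizer at $\ker\bar\tau$. The kernel of $\theta_\tau=\tau\otimes\theta:\BB\to R$ is generated by the element $\xi_\tau$ which is $\pi-[\tau(\pi)^\flat]$ in $\BB_{\bar\tau}$ and $1$ in the other factors.

Let $\BM^S\subset\BM$ be the inverse image of $\Omega[S]$. We obtain chains
\begin{equation}\label{chain}
\varphi(\BM)=\BM^\emptyset\subset\cdots\subset\BM^S\subset\cdots\subset\BM^I=\BM\subset\varphi^{-1}(\BM)\subset\varphi^{-2}(\BM)\subset\cdots\subset\Lambda\otimes\BA.
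\end{equation}
All terms are projective over $\BB$. Indeed, the base change of $\BM$ to the Witt ring of a closed point is torsion-free over a product of discrete valuation rings. A basis of each factor lifts locally by Nakayama's lemma, and the lift is a basis by comparison of ranks over $\BA$. Moreover, $\BM/\BM^S$ is filtered by projective $\BB/\xi_\tau$-modules, so it has projective dimension at most one. Hence $\BM^S$ is projective too.

Fix $\sigma\in I$. A subscript $\sigma$ will denote reduction modulo $\xi_\sigma$. We abbreviate $(\Lambda\otimes\BA)_\sigma$ to $\Lambda_\sigma$; it is a trivial bundle of rank $r_\sigma+s_\sigma$.

\subsection{The new lattices}

Let $\CW^+$ be the image of $(\zeta_p-1)^{-1}\HT:\Lambda_\sigma\to W_\sigma\otimes R[1/p]$. By \eqref{etale},
\begin{equation}\label{bounds}
\CW_\sigma\subset\CW^+\subset(\zeta_p-1)^{-1}\CW_\sigma.
\end{equation}
So $\CW^+$ is determined by torsion points of bounded order. It therefore comes from a coherent lattice on a model, at all places above $p$ at once. After a modification, it is locally free. The kernel of $\Lambda_\sigma\to\CW^+$ is then locally free, and by \eqref{dieudonne} it is a lattice $\CQ^+$ in $Q_\sigma$. It also comes from a model. Over $R$ we have
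\begin{equation}\label{HT}
0\lra\CQ^+\lra\Lambda_\sigma\lra\CW^+\lra0.
\end{equation}

In type (H), consider the locus where the fibers are ordinary or toric. There $\Omega=\Xi\otimes\CO$ on the formal completion, where $\Xi$ is the character group of the multiplicative part of $\CA[p^\infty]$. On the ordinary locus, $\HT$ is induced by a surjection $\Lambda\to\Xi$. So we can extend $\CW^+$ over the boundary as $(\zeta_p-1)^{-1}\CW_\sigma$.

Let $y$ be a large integer. Define $\ol\CW_y$ and $\ol\CQ_y$ by using the lattices $\CW^+,\CQ^+$ at primes $p\le y$, the lattices $\CW_\sigma,\CH_\sigma/\CF_\sigma$ at primes $p>y$, and the Hodge metrics.

\subsection{Local Chern characters}

Let $\CT$ be a finitely presented sheaf on $\CU^+$, localized at $v$, which is killed by a power of $p$ and has Tor-dimension at most one. It descends to a perfect complex on a finite cover of $\CU$, and exact triangles descend as well \cite[3.20]{TT}. Take its localized Chern character \cite[\S18.1, \S20.1]{Ful}, push it forward, and divide by the degree of the cover. This gives classes
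$$
\ch_i(\CT)\in\mathrm{CH}_{n+1-i}(\CU_v)_\QQ,\qquad n=\dim X,
$$
which are additive in exact sequences. For a vector bundle $\CE$ on a vertical Cartier divisor $G$, we have
\begin{equation}\label{GRR}
\ch_1(\CE)=\mathrm{rk}(\CE)[G],\qquad \ch_2(\CE)=\Big(c_1(\CE)-\frac{\mathrm{rk}(\CE)}2G\Big)\cap[G].
\end{equation}

\begin{prop}\label{local}
Let $\sigma\notin S$. The map $\BM_\sigma^{S\cup\{\sigma\}}\to\Lambda_\sigma$ is injective. If $\CT$ is its cokernel, then $\ch_1(\CT)\in\QQ\,[\CU_v]$, and
$$
\ch_2(\CT)=\Big(\sum_{\tau\notin S\cup\{\sigma\}}v(\fd_{\sigma\tau})\,c_1(W_\tau)
+\sum_{k\ge1}\ \sum_{\bar\tau=\bar\sigma^{p^k}}\frac{c_1(W_\tau)}{e\,p^{2k}}\Big)\cap[\CU_v].
$$
Here $e$ is the ramification index of $\ker\bar\sigma$ over $p$. The specialization $c_1(W_\tau)\cap[\CU_v]$ can be computed with any lattice.
\end{prop}

\begin{proof}
Refine the part of \eqref{chain} after $\BM^{S\cup\{\sigma\}}$ by the modules $\varphi^{-k}(\BM^{S'})$. There is one graded piece for each pair $(k,\tau)$ with $k=0$ and $\tau\notin S\cup\{\sigma\}$, or with $k\ge1$ and $\tau\in I$. This piece is the twist by $\varphi^{-k}$ of a bundle $\CW_\tau^{S'}$.

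The element $\xi_\sigma$ acts on the piece through a nonzero element of $O_{\CC_p}$, hence injectively. The reduction modulo $\xi_\sigma$ is a vector bundle over $R/\varpi$, where $\varpi=\theta_\sigma\varphi^{-k}(\xi_\tau)$. Its first Chern class on the special fiber is $p^{-k}c_1(\CW_\tau^{S'})$.

For $k=0$ we have $v(\varpi)=v(\fd_{\sigma\tau})$. For $k\ge1$, the element $\varpi$ is a unit unless $\bar\tau=\bar\sigma^{p^k}$. In that case
$$
\varpi=\sigma(\pi)-\tau(\pi)^{1/p^k},\qquad v(\varpi)=\frac1{e\,p^k}.
$$
By \eqref{GRR}, the piece contributes exactly the term indexed by $(k,\tau)$ to $\ch_2$, and a multiple of $[\CU_v]$ to $\ch_1$.

It remains to treat the cokernel $\CT_k$ of $\varphi^{-k}(\BM)_\sigma\to\Lambda_\sigma$. By \eqref{etale}, it is a module over
$$
\BB/(\xi_\sigma,\varphi^{-k}(t))=R/(\zeta_{p^{k+1}}-1).
$$
In particular the map is injective. For large $k$ this ring equals $\BB_{\bar\sigma}/(\pi,\varphi^{-k}(t))$, since both ideals contain $\pi$ and $[\sigma(\pi)^\flat]$. Let $q=p^f$ be the norm of $\ker\bar\sigma$. The map $\varphi^f$ preserves $\BB_{\bar\sigma}$ and fixes $\pi$. Hence $\CT_k$ is the pull-back of $\CT_{k+f}$ under the $q$-th power map of $\CO/p$.

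Blow up the Fitting ideals of $\CT_{k+f}$. Then this sheaf is locally $\bigoplus_j\CO/(t_j)$ with $1=t_0\mid t_1\mid t_2\mid\cdots$. Each quotient $t_{j-1}\CT_{k+f}/t_j\CT_{k+f}$ is a vector bundle on the divisor $\mathrm{div}(t_j/t_{j-1})$. Passing to $\CT_k$ multiplies these divisors, and the first Chern classes of these bundles, by $q$. So \eqref{GRR} gives
$$
\ch_i(\CT_k)=q^i\ch_i(\CT_{k+f}),\qquad i=1,2.
$$
Thus $\ch_i(\CT_k)=(1-q^{-i})^{-1}\big(\ch_i(\CT_k)-\ch_i(\CT_{k+f})\big)$. The difference is the contribution of the pieces with indices $k+1,\dots,k+f$. Therefore $\ch_i(\CT_k)$ is the sum of the remaining geometric series.
\end{proof}

Let $\CQ^S$ be the kernel of $\BM_\sigma^{S\cup\{\sigma\}}\to\CW_\sigma^S$; it is a lattice in $Q_\sigma$. The bundle $\CQ^\emptyset$ is a quotient of $\BM^\emptyset_\sigma=\CH_\sigma$, so it equals $\CH_\sigma/\CF_\sigma$. Applying the case $k=0$ of the above computation to $\BM^{\{\sigma\}}\subset\BM^{S\cup\{\sigma\}}$, we get
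\begin{equation}\label{det}
\det\CW_\sigma^S\otimes\det\CQ^S=\sigma(\fd_E)^{r_\sigma}\prod_{\tau\in S}\fd_{\sigma\tau}^{-r_\tau}\cdot\det\CH_\sigma.
\end{equation}
By \eqref{HT}, there is also an exact sequence
\begin{equation}\label{snake}
0\lra\CQ^+/\CQ^S\lra\CT\lra\CW^+/\CW_\sigma^S\lra0.
\end{equation}

\begin{lem}\label{constant det}
The classes $\det\ol\CH_\sigma$ and $\det\ol\CW_y+\det\ol\CQ_y$ are constant.
\end{lem}

\begin{proof}
They differ by a constant, by \eqref{det}, \eqref{snake} and the assertion on $\ch_1$. This settles type (H), where we use the lemma to extend $\CQ_y$ over the boundary.

In type (C), the monodromy of $\det H_\sigma$ consists of units of $E$ all of whose absolute values are $1$. So it is finite. On a finite cover there is a horizontal generator, whose norm is constant at each archimedean place. Its divisor in $\det\CH_\sigma$ is vertical. By \eqref{HT}, with $y$ large, this divisor has degree zero on every vertical curve. By Zariski's lemma, it is a rational combination of whole fibers.
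\end{proof}

\subsection{Sum over the primes}\label{sec sum}

Assume that the signature at $\sigma$ is $(1,1)$, and put $\ol\CL_y=\ol\CW_y-\ol\CQ_y$.

\begin{prop}\label{sum}
There is an absolute constant $\kappa_0$ such that
$$
\lim_{y\to\infty}\ol\CL_y^2\cdot\ol D=(\ol\CL_\sigma^S)^2\cdot\ol D
+2\Big(\kappa_0L_\sigma+\sum_{\tau\in\Sigma}Z(a_{\tau,\sigma|_F},-1)L_\tau-\sum_{\tau\in S}\delta_{\sigma\tau}L_\tau\Big)\cdot D.
$$
Here $\ol D$ is as in Theorem \ref{key}; in type (H), its metrics may also be truncated.
\end{prop}

\begin{proof}
By \eqref{def L} and \eqref{det}, we have $\ol\CW_\sigma^S-\ol\CQ^S=\ol\CL_\sigma^S-\delta$. At a place $v$, the sequence \eqref{snake} gives
$$
2\ch_2(\CT)=\big((\CW^+)^2-(\CW^S_\sigma)^2\big)+\big((\CQ^+)^2-(\CQ^S)^2\big).
$$
Each difference of squares is understood as a class supported on the special fiber. The classes $\CW^++\CQ^+$ and $\CW_\sigma^S+\CQ^S$ are constant, so
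$$
(\CW^+-\CQ^+)^2-(\CW_\sigma^S-\CQ^S)^2=4\ch_2(\CT).
$$
In type (H), this identity on $\CU_v$ determines the left side on $\CX_v$ up to a boundary cycle of dimension $n-1\ge1$. Such a cycle has degree zero against $D_1\cdots D_{n-1}$.

Now apply Proposition \ref{local}, multiply by $n_v\log p$, and sum over $v$. The inertia group at $v$ permutes transitively the $e$ embeddings with a given reduction. So the Euler product gives
$$
\sum_vn_v\log p\sum_{k\ge1,\ \bar\tau=\bar\sigma^{p^k}}\frac1{e\,p^{2k}}=-Z(a_{\sigma\tau},2).
$$
Put $\mu(a)=\sum_\chi\langle a,\chi\rangle\log f_\chi$, where $f_\chi$ is the Artin conductor. Then $\mu(a_{\sigma\sigma})=\delta$, and $\mu(a_{\sigma\tau})=-\delta_{\sigma\tau}$ for $\tau\ne\sigma$. This follows from \cite[IV, Proposition 3; VI, \S2]{Ser}; see also \cite[\S I.2]{Col}. The limit therefore exists and equals
$$
(\ol\CL_\sigma^S)^2\cdot\ol D-2\sum_{\tau\in S}\delta_{\sigma\tau}L_\tau\cdot D-2\sum_{\tau\in I}\big(Z(a_{\sigma\tau},2)+\mu(a_{\sigma\tau})\big)L_\tau\cdot D.
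$$

Grouping the embeddings by their restrictions to $F$ replaces $E$ by $F$ in the last sum. Then only even characters occur. Their functional equations give, for embeddings of $F$,
$$
Z(a_{\sigma\tau},2)+\mu(a_{\sigma\tau})=-Z(a_{\tau\sigma},-1)-\kappa_0\,a_{\sigma\tau}(1).
$$
Here $\kappa_0$ is the sum of the logarithmic derivatives of $\pi^{-s/2}\Gamma(s/2)$ at $2$ and at $-1$.
\end{proof}

\section{Positivity}\label{sec positivity}

In this section the family has arbitrary rank. Let $Y=\BP(W_\sigma)$ be the bundle of rank one quotients, taken over $\ol X$ in type (H). Let $P=\CO(1)$, and let $\ol\CP$ and $\ol\CP_y$ be its hermitian models defined by $\ol\CW_\sigma$ and $\ol\CW_y$. Put $\nu=r_\sigma+s_\sigma-1$.

By Griffiths' curvature formula, the curvature of $P$ at a unit vector $u\in W_\sigma$ is a sum of two semipositive forms. One is the Fubini--Study form along the fiber, of rank $r_\sigma-1$. The other is the squared norm of the Kodaira--Spencer image of $u$ in $Q_\sigma$, of rank at most $s_\sigma$. Hence $c_1(\ol P)^{\nu+1}=0$. In type (H) there is no mass on the boundary, since the metric has finite energy. So in both types $P$ is nef and $P^{\nu+1}$ is numerically trivial. We will prove the following arithmetic counterpart.

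\begin{prop}\label{proportional}
Assume that $m=\dim Y-\nu\ge1$ and that $P^\nu$ is not numerically trivial. Then there are real numbers $c_y$ such that
$$
\ol\CP_y^{\nu+1}\cdot\ol D=c_y\,P^\nu\cdot D+o(1)\qquad(y\to\infty).
$$
Here $\ol D$ is any fixed product of $m$ hermitian line bundles on a model of $Y$, with continuous metrics of curvature bounded below.
\end{prop}

Fix a nef hermitian line bundle $\ol\CM$ on $\BP(\CW_\sigma)$, with $\CM$ ample and with a smooth positive metric. We take it sufficiently positive, independently of $y$.

\subsection{Heights of points}

We use Bost's slope method. Let $L$ be a symmetric ample line bundle on an abelian variety $A$ of dimension $d$ over $\ol\QQ$. There is a Moret-Bailly model of $(A,L)$ on which any given finite set of points extends to sections. It is a smooth group scheme with semi-abelian identity component, and the degree of $L$ along a section is the N\'eron--Tate height. The lattice of global sections of $L$, with its $L^2$-norms, is semistable of slope
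$$
-\frac12h_\Fal(A)+\frac14\log h^0(L)+O_d(1).
$$
See \cite[Th\'eor\`eme 4.2]{Bo1} and \cite[Theorem 4.10]{Bo2}.

\begin{lem}\label{slope}
Endow $\Lie(A)$ with the N\'eron lattice and the Riemann forms of $L$. For every line $\ell\subset\Lie(A)$ and every integer $r\ge2$,
$$
\wh\deg(\ell)\le\frac{h_\Fal(A)}{r-1}+O(\log r).
$$
The implied constant depends only on $d$ and $h^0(L)$.
\end{lem}

\begin{proof}
Put $L'=L^{\otimes3r}$, and let $a$ be a torsion point. The bundle $L'$ separates jets of order $r$. So $H^0(A,L')$ surjects onto the $r$-dimensional space $J$ of jets of order less than $r$ at $a$, along the one-parameter subgroup tangent to $\ell$. Give $J$ the quotient lattice and norms. By semistability, $\wh\deg(J)\ge-\frac r2h_\Fal(A)-O(r)$.

The Wronskian $\det(\partial^js_i(a))_{0\le i,j<r}$, for $\partial\in\ell$, defines a nonzero map
$$
\det J\lra (a^*L')^{\otimes r}\otimes\ell^{\otimes-r(r-1)/2}.
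$$
It does not depend on the local connection used to differentiate. It is integral, because an integral $\partial$ extends to an invariant vector field on the model.

At an archimedean place, use the Chern connection $\nabla$, a unit vector $\partial$, and an orthonormal basis $(s_i)$ of $H^0(A,L')$. By Hadamard's inequality, the norm of the Wronskian map is at most $\prod_{j<r}b_j(a)^{1/2}$, where $b_j=\sum_i\|\nabla_\partial^js_i\|^2$. The commutator of $\nabla_\partial$ with its adjoint is the scalar $3\pi r$, and the adjoint kills holomorphic sections. Hence the mean of $b_j$ over $A(\CC)$ is $h^0(L')\,j!\,(3\pi r)^j$.

Average the resulting inequality of degrees over $a\in A[N]$, use the concavity of $\log$, and let $N\to\infty$. We obtain
$$
-\frac r2h_\Fal(A)\le-\frac{r(r-1)}2\wh\deg(\ell)+O(r^2\log r).
$$
This is the assertion.
\end{proof}

A point $x\in Y$ outside the boundary gives a rank one quotient of $\Omega$, hence a line in the Lie algebra. The Faltings height of the fiber is at most $h_{\ol\CM}(x)+O(1)$. Taking $r=y+1$, we get uniformly in $x$
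\begin{equation}\label{points}
h_{\ol\CP}(x)+y^{-1}h_{\ol\CM}(x)\ge-O(\log y).
\end{equation}
By \eqref{bounds}, the same holds for $\ol\CP_y$.

\subsection{Special fibers}

\begin{lem}\label{vertical}
The bundle $\CP_y+y^{-1}\CM$ is nef on every special fiber. For $p\le y$, the class $\CP_y^{\nu+1}$ is numerically trivial on complete subvarieties of characteristic $p$ lying over $\CU$.
\end{lem}

\begin{proof}
Let $p\le y$. By \eqref{HT}, on a finite cover of the special fiber of $\CU$, the bundle $\CW^+$ is a quotient of a trivial bundle of rank $\nu+1$. So there $\CP_y$ is pulled back from $\CO(1)$ on $\BP^\nu$. This proves both assertions over $\CU$.

In type (H), the bundle $\CW^+$ has degree zero on boundary curves. Consider a curve which meets both $\CU$ and the boundary. Near its boundary points, the generating sections of $\CW^+$ come from locally constant sections of $\Xi/p$. So they extend to these points on a normal cover of the curve, and the degree is non-negative.

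Let $p>y$. Choose an ample $\CM_0$ on $\CX$ such that $\Omega\otimes\CM_0$ and $\Lie(\CA^t)\otimes\CM_0$ are globally generated. We may assume that $\CM-\CM_0$ is nef on the fibers. Let $C$ be a complete curve in $\CX$ of characteristic $p$, and let $\mathrm{Fr}$ be its absolute Frobenius.

If $C\subset\CU$, then $\CH\otimes\CM_0$ is nef on $C$, being an extension of nef bundles. It surjects onto $\mathrm{Fr}^*\Omega\otimes\CM_0$ by the Verschiebung. If $C$ meets the boundary, then the Verschiebung $\Omega\to\mathrm{Fr}^*\Omega$ is generically surjective on $C$. In both cases $\mathrm{Fr}^*\Omega\otimes\CM_0$ is nef on $C$. Hence $\CP+p^{-1}\CM_0$ is nef in characteristic $p$, which suffices.
\end{proof}

\subsection{Cusps}

\begin{lem}\label{regularize}
In type (H), there are smooth weights $w_y'$ on $P$ with curvature at least $-y^{-1}c_1(\ol\CM)$ and with
$$
w_0-O(\log y)\le w_y'\le w_0+O(1).
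$$
\end{lem}

\begin{proof}
Let $w_M$ be the weight of $\ol\CM$. Take a basis $(s_i)$ of $H^0(\ol X,yP+M)$ which is orthonormal for $yw_0+w_M$, and put
$$
yw_y'+w_M=\frac12\log\sum_i|s_i|^2.
$$
The curvature bound is clear, and the upper bound follows from the mean value inequality.

For the lower bound at a point $x$, take a frame $s_0$ of $yP+M$ on a ball of fixed size about $x$, with norm $\exp(O(y))$ on the ball. Let $\chi$ be a cut-off function equal to $1$ near $x$. Solve $\bar\partial u=\bar\partial(\chi s_0)$ by H\"ormander's theorem, with the weight $yw+w_M+n\chi\log|z-x|$. This is possible because $\ol\CM$ is sufficiently positive, and it forces $u(x)=0$. By \eqref{growth}, the squared norm of $\bar\partial(\chi s_0)$ is at most
$$
\exp(O(y))\int_{\ol X}(2+g_\partial)^{O(y)}\le y^{O(y)}.
$$
Since $w\le w_0+O(1)$, the holomorphic section $\chi s_0-u$ has norm at most $y^{O(y)}$ for the smooth weight. Its value at $x$ is $s_0(x)$. This gives the lower bound.
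\end{proof}

\subsection{The Hodge index theorem}

We use the following form of the arithmetic Hodge index theorem \cite[Theorem 1.3]{YZ}. On a normal projective variety of dimension $N$, let $\ol L_1,\dots,\ol L_{N-1}$ be nef with big generic fibers, and let $\ol G$ be a difference of nef classes. If $G\cdot L_1\cdots L_{N-1}=0$, then $\ol G^2\cdot\ol L_1\cdots\ol L_{N-1}\le0$.

\begin{proof}[Proof of Proposition \ref{proportional}]
In type (H), first replace the weight $w$ of $\ol\CP_y$ by the continuous weight $\max(w,w_y'-\log y)$. By \S\ref{sec cusps}, this changes $\ol\CP_y^{\nu+1}\cdot\ol D$ by an archimedean term which is $o(1)$. The bound \eqref{points} remains true. It now holds at boundary points as well, by Lemma \ref{regularize}, because $P$ is torsion on the normalized boundary components.

In both types we can therefore choose a constant $c$ such that
$$
\ol\CN=\ol\CP_y+y^{-1}\ol\CM+c\log y
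$$
is nef for all large $y$. Its generic fiber $N$ is big. By \eqref{bounds} and the estimate $\sum_{p\le y}\frac{\log p}{p-1}=O(\log y)$, the class $2\ol\CM+c'\log y-\ol\CN$ is effective for some fixed $c'$. Hence every intersection number of copies of $\ol\CN$ with fixed nef classes lies between $0$ and $O(\log y)$.

By multilinearity, we may assume that the factors $\ol D_j$ of $\ol D$ are nef with ample generic fibers. Put
$$
\langle\ol G,\ol G'\rangle=\ol\CN^\nu\cdot\ol D_2\cdots\ol D_m\cdot\ol G\cdot\ol G',\qquad
d(G)=N^\nu\cdot D_2\cdots D_m\cdot G.
$$
By our assumptions, $d(M)$ has a positive limit and $d(N)=O(1/y)$. Write $\ol G^0=\ol G-\frac{d(G)}{d(M)}\ol\CM$. The pairing is negative semidefinite on such classes. Since $\langle\ol\CN,\ol\CN\rangle\ge0$, we have
$$
0\le-\langle\ol\CN^0,\ol\CN^0\rangle\le O(y^{-1}\log y),\qquad
0\le-\langle\ol D_1^0,\ol D_1^0\rangle\le O(\log y).
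$$
The Cauchy--Schwarz inequality gives $\langle\ol\CN^0,\ol D_1^0\rangle=O(y^{-1/2}\log y)$. Hence
$$
\langle\ol\CN,\ol D_1\rangle=\frac{d(D_1)}{d(M)}\langle\ol\CN,\ol\CM\rangle+o(1).
$$

Thus the ratio $(\ol\CN^{\nu+1}\cdot\ol D)/(P^\nu\cdot D)$ changes by $o(1)$ when $\ol D_1$ is replaced by $\ol\CM$. Repeating this for the other factors, we see that the ratio is independent of $\ol D$ up to $o(1)$. Finally,
$$
\ol\CN^{\nu+1}\cdot\ol D=\ol\CP_y^{\nu+1}\cdot\ol D+(\nu+1)(c\log y)\,P^\nu\cdot D+O(y^{-1}\log y).
$$
The proposition follows.
\end{proof}

\section{Comparison of families}\label{sec comparison}

We now show that the constant of proportionality does not depend on the family.

\begin{prop}\label{universal}
There is an absolute constant $\kappa_1$ with the following property. For every family with signature $(1,1)$ at $\sigma$, we have
$$
\lim_{y\to\infty}\ol\CL_y^2\cdot\ol D=2\kappa_1L_\sigma\cdot D.
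$$
Here $\ol D$ is any product of $\dim X-1$ hermitian line bundles, with continuous metrics of curvature bounded below.
\end{prop}

Together with Proposition \ref{sum}, this proves Theorem \ref{key} with $\kappa=\kappa_1-\kappa_0$. In type (H), we first truncate the metrics of $\ol D$ and then pass to the limit.

\subsection{Restriction to curves}

Suppose that $s_\sigma=1$ and that the family has type (C). Let $\ol D_1,\dots,\ol D_{n-1}$ be hermitian line bundles on a model of $X$. Choose rational sections whose divisors meet properly on the generic fiber in a $1$-cycle $C$. Then for large $y$,
\begin{equation}\label{restrict}
\ol\CP_y^{\nu+1}\cdot\ol D=(\ol\CP_y|_{Y_C})^{\nu+1}.
\end{equation}
Indeed, the other terms of the induction formula for intersection numbers are of two kinds. The archimedean integrals contain the form $c_1(\ol P)^{\nu+1}=0$. The vertical cycles lie over a finite set of primes independent of $y$, so they contribute zero by Lemma \ref{vertical}.

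The same formula holds in type (H) if the first section is invertible along the boundary of the model, and has norm one near the boundary at the archimedean places.

For a family of type (C) over a curve, define on a regular model
$$
\ch_y(A,\sigma)=\wh\deg\big(\wh\ch_2(\ol\CW_y)+\wh\ch_2(\ol\CQ_y)\big).
$$
This number is additive for products and vanishes for constant families. In signature $(1,1)$, Lemma \ref{constant det} gives $\ch_y(A,\sigma)=\frac14\ol\CL_y^2$.

In signature $(2,1)$, the projective bundle formula gives
$$
\ol\CP_y^3=\hat c_1(\ol\CW_y)^2-\hat c_2(\ol\CW_y)+\alpha\deg W_\sigma.
$$
Here $\alpha$ is an absolute constant, because the fiber integrals of the Bott--Chern terms are linear and unitarily invariant in the curvature of $W_\sigma$. Let $\beta_y$ be the constant $\det\ol\CW_y+\ol\CQ_y$. Then
\begin{equation}\label{rank three}
\ol\CP_y^3=\ch_y(A,\sigma)+(\alpha+\beta_y)\deg W_\sigma.
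\end{equation}

\begin{lem}\label{isogeny}
Let $(A,E,\sigma)$ and $(A',E',\sigma')$ be families of type (C) over the same curve. Suppose that an element of $\Hom(A',A)\otimes\ol\QQ$ induces an isomorphism $H_\sigma\to H'_{\sigma'}$ which multiplies the metric at each archimedean place by a constant. Then $\ch_y(A,\sigma)=\ch_y(A',\sigma')$ for large $y$.
\end{lem}

\begin{proof}
Rescaling the metrics has no effect, since $\deg H_\sigma=0$. At primes $p>y$ the lattices agree. After multiplication by an integer, the element gives injections $\Lambda_\sigma\to\Lambda'_{\sigma'}$ with constant matrices, compatible with \eqref{HT}. Each cokernel is a sum of sheaves $\CO/\varpi$ with $\varpi$ constant, so its $\ch_2$ is zero. By additivity, the changes in $\wh\ch_2(\ol\CW_y)$ and in $\wh\ch_2(\ol\CQ_y)$ cancel.
\end{proof}

\subsection{Avoiding the boundary}

Let $X$ be either a Hilbert modular variety, or a connected unitary Shimura variety with signature $(2,1)$ at all elements of a CM type $\Phi$. On a finite cover, choose a principally polarized abelian scheme isogenous to the universal one. Let $\CX^*$ be the closure of the image of $X$ in the minimal compactification of the Siegel moduli space over $O_K$. It is projective, and the Hodge bundle is ample on it \cite[V.2.3]{FC}. Denote its boundary by $\partial$.

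\begin{lem}\label{boundary}
The scheme $\partial$ is finite over $O_K$. If a closed subscheme $\CZ\subset\CX^*$ is disjoint from $\partial$, then every sufficiently large and divisible power of the Hodge bundle has a section which vanishes on $\CZ$ and is invertible on $\partial$.
\end{lem}

\begin{proof}
A closed point of $\partial$ is the specialization of a point of $X(\ol\QQ_p)$. It is represented by the reduction of the abelian part of the Raynaud extension. In the Hilbert case this abelian part is zero. In the unitary case it has signature $(1,0)$ on $\Phi$, so it has complex multiplication of type $\Phi$ by a fixed order. There are only finitely many such principally polarized abelian varieties.

So the closed points of $\partial$ lie in the closure of finitely many algebraic points, and $\partial$ is finite. Its Picard group is then finite. The second assertion follows from Serre's vanishing theorem.
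\end{proof}

\subsection{Proof of Proposition \ref{universal}}

Fix a compact Shimura curve $C_0$ attached to a quaternion algebra over $\QQ$. View its universal abelian surface $A_0$ as a family of rank two for an imaginary quadratic field $E_0$, and fix an embedding $\sigma_0$ of $E_0$. By Proposition \ref{sum}, the limit in Proposition \ref{universal} exists for this family. We take it as the definition of $\kappa_1$.

\subsubsection*{Curves}

Let $A\to C$ be a family of type (C) over a curve, with signature $(1,1)$ at $\sigma$. By Lemma \ref{isogeny}, we may apply the tensor construction $\otimes\,O_{E'}$ to $A$ and $A_0$, for a larger CM field $E'$. So we may assume that both families have the same CM field $E$, with $F\ne\QQ$, and the same embedding $\sigma$.

Choose a CM type $\Phi\ni\sigma$ such that $s_\tau(A)\le1$ for all $\tau\in\Phi$. There are constant abelian varieties $J,J_0$ with complex multiplication by $O_E$ such that $A\times J$ and $A_0\times J_0$ have signature $(2,1)$ at every $\tau\in\Phi$. Their rational homology groups are skew-hermitian spaces of rank three with the same signatures. Scaling the polarization of $J_0$ by a totally positive element of $F$, we make their discriminants equal. By Landherr's theorem, the two spaces are then isometric.

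Thus finite covers of $C$ and $C_0$ map to one connected unitary Shimura variety $\Sh$, of dimension $2g\ge4$. The two product families are isogenous to the pull-backs of the universal family, compatibly with the polarizations. If the map from $C$ is constant, then $\ch_y(A,\sigma)$ and $\deg W_\sigma$ both vanish, and we are done. Assume that it is not constant.

Let $\CZ\subset\CX^*$ be the closure of the images of the two curves. It is disjoint from $\partial$, since both families have good reduction everywhere. Take a section as in Lemma \ref{boundary}. We may add to it a general section vanishing on $\CZ\cup\partial$. By Bertini's theorem, its divisor in $\Sh$ is then irreducible. This divisor is projective, contains both curves, and parametrizes abelian varieties with good reduction everywhere.

Cut the divisor down to an irreducible surface containing both curves, and resolve the singularities. We obtain a family of type (C) and signature $(2,1)$ over a smooth surface. This surface contains curves mapping onto the images of $C$ and $C_0$.

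Apply Proposition \ref{proportional} to this family, with $\nu=2$ and $m=1$. Its hypothesis holds because $\deg W_\sigma>0$ on $C_0$. By \eqref{restrict} and \eqref{rank three}, every fixed curve on the surface satisfies
$$
\ch_y=(c_y-\alpha-\beta_y)\deg W_\sigma+o(1).
$$
By Lemma \ref{isogeny}, the same relation holds for $A$ and for $A_0$. The relation for $A_0$ shows that $c_y-\alpha-\beta_y\to\kappa_1$. The relation for $A$ is then the assertion.

\subsubsection*{Compact families}

By Lemma \ref{constant det}, the class $\ol\CL_y$ differs from $2\ol\CP_y$ by a constant. So \eqref{restrict} gives $\ol\CL_y^2\cdot\ol D=(\ol\CL_y|_C)^2$ for large $y$. Apply the case of curves to the normalizations of the components of $C$.

\subsubsection*{Hilbert modular varieties}

Proposition \ref{proportional} gives numbers $c_y'$ with $\ol\CL_y^2\cdot\ol D=2c_y'L_\sigma\cdot D+o(1)$ for all $\ol D$. To find their limit, take for $D_1$ a power of the Hodge bundle, with a section as in Lemma \ref{boundary}. Give it a smooth metric for which this section has norm one near the boundary. Take the other $D_j$ very ample, with general sections.

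The components of the resulting cycle $C$ carry families of type (C), and $L_\sigma\cdot C>0$. By \eqref{restrict} and the case of curves, $c_y'\to\kappa_1$. This proves Proposition \ref{universal}, and with it Theorem \ref{key}.

\section{Modular heights}\label{sec heights}

We deduce the three theorems with $\kappa$ left undetermined, and then compute $\kappa$.

\subsection{Expansion of the top power}

Let $\sigma_1,\dots,\sigma_n$ be the elements of $\Sigma$, and put $L_i=L_{\sigma_i}$. On our Shimura varieties, $L_i^2$ is numerically trivial and $\vol=L_1\cdots L_n$ is positive.

\begin{lem}\label{expand}
Let $\ol\CK_i$ be hermitian models of $L_i$. Suppose that $\ol\CK_i^2\cdot\ol D=2\sum_jc_{ij}L_j\cdot D$ for every monomial $\ol D$ of degree $n-1$ in these classes. Then the height of $X$ with respect to $\sum_i\ol\CK_i$ is
$$
\sum_ic_{ii}+\frac13\sum_{i\ne j}c_{ij}.
$$
\end{lem}

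\begin{proof}
The height is $\vol^{-1}\sum\prod_i\ol\CK_i^{m_i}/m_i!$, summed over exponents with $\sum m_i=n+1$. Each monomial contains a square. By the hypothesis, only two kinds can be nonzero:
$$
\ol\CK_i^2\prod_{k\ne i}\ol\CK_k=2c_{ii}\vol,\qquad \ol\CK_i^3\prod_{k\ne i,j}\ol\CK_k=2c_{ij}\vol\quad(j\ne i).
$$
The formula follows.
\end{proof}

For embeddings of $F$ we have
$$
Z(a_{\sigma\sigma},s)=\frac1g\frac{\zeta_F'(s)}{\zeta_F(s)},\qquad \sum_{\sigma,\tau\in\Sigma}a_{\tau\sigma}=a_\Sigma.
$$
Apply Theorem \ref{key} with $S=\emptyset$. In the situation of Theorem \ref{quaternionic}, we get
\begin{equation}\label{formula 3}
h_{\ol\CL}(X)=-\frac{2n}{3g}\frac{\zeta_F'(-1)}{\zeta_F(-1)}-\frac13Z(a_\Sigma,-1)+n\kappa.
\end{equation}
For $n=g$ we have $a_\Sigma=g$, and the right side becomes
$$
h_0=-\frac23\frac{\zeta_F'(-1)}{\zeta_F(-1)}-\frac g3\frac{\zeta'(-1)}{\zeta(-1)}+g\kappa.
$$

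\subsection{Hilbert modular varieties}

Assume $g\ge2$. Put $S_i=\{\sigma_1,\dots,\sigma_{i-1}\}$ and $\ol\CK_i=\ol\CL_{\sigma_i}^{S_i}$.

For any family of rank two, the inclusion $\CH\subset\bigoplus_\sigma\CH_\sigma$ has determinant $d_E$. The trace isomorphism $\det\CH\simeq\CO$ is given by $(2\pi i)^{-d}\int$, so it identifies $2\det\ol\Omega-\det\ol\CH$ isometrically with $2\bar\lambda$. Thus
\begin{equation}\label{faltings}
2\det\ol\Omega-\sum_{\sigma\in I}\det\ol\CH_\sigma=2\bar\lambda-\log d_E.
\end{equation}
Also $\sum_{j<i}\delta_{\sigma_i\sigma_j}=\frac12\log d_F$. Hence \eqref{def L} gives
$$
\sum_i\ol\CK_i=2\bar\lambda+\frac12\log d_F.
$$
By Theorem \ref{key} and Lemma \ref{expand}, the height for this class is $h_0+\frac16\log d_F$. Therefore
\begin{equation}\label{formula 1}
2h_\Fal(X)=h_0-\frac13\log d_F.
\end{equation}

\subsection{Totally indefinite division algebras}

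Let $X$ be as in Theorem \ref{twisted}. Choose a CM extension $E/F$ which is inert at every $\fp\mid d_B$. By Eichler's theorem there is an embedding $O_E\subset O_B$; see \cite[Chapters 30--31]{Voi}. Write $B=E+E\mathbf j$, where $\mathbf j$ conjugates $E$. Choose a polarization whose Rosati involution conjugates $E$ and fixes $\mathbf j$.

Let $\tau_i,\tau_i^c$ be the embeddings of $E$ above $\sigma_i$, and let $S_i$ consist of all embeddings above $\sigma_1,\dots,\sigma_{i-1}$. For $\tau$ above $\sigma_i$, write $\CW(\tau)=\CW_\tau^{S_i}$ and $\ol\CL(\tau)=\ol\CL_\tau^{S_i}$. Put
$$
\ol\CK_i=\frac12\big(\ol\CL(\tau_i)+\ol\CL(\tau_i^c)\big),\qquad
\ol\CV_i=\frac12\big(\ol\CL(\tau_i)-\ol\CL(\tau_i^c)\big).
$$

We write $\equiv$ for equality after intersecting with any $g-1$ hermitian line bundles. The right side of Theorem \ref{key} is the same for $\tau_i$ and $\tau_i^c$. By the additivity of $\mu$, its coefficients $c_{ij}$ are those of the Hilbert case. Hence
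\begin{equation}\label{KV}
\ol\CK_i\cdot\ol\CV_i\equiv0,\qquad \ol\CK_i^2+\ol\CV_i^2\equiv2\sum_jc_{ij}L_j.
\end{equation}

The bundles $\CW(\tau_i)$ and $\CW(\tau_i^c)$ are the saturated eigenlines of $\CG_i=\Omega[S_{i+1}]/\Omega[S_i]$. The element $\mathbf j$ exchanges their generic fibers, and it has constant norm at each archimedean place. We now consider a finite place $v$. Let $\fp$ be the prime of $F$ which it induces through $\sigma_i$.

\subsubsection*{Split prime}

Assume $\fp\nmid d_B$. By Morita equivalence, $\CG_i$ is at $v$ the tensor product of a line bundle with a constant module, which is free of rank one over $O_E\otimes_{O_F,\sigma_i}O_{K,v}$. So the divisor of $\mathbf j$ is a multiple of $\CX_v$. The sum of the two eigenlines has index $\fd_{\tau_i\tau_i^c}$ in $\CG_i$.

The assertion on the index also holds for $\fp\mid d_B$, where $E/F$ is unramified. We have
$$
2\sum_i\delta_{\tau_i\tau_i^c}=\log(d_E/d_F^2),\qquad \sum_i\sum_{\tau\mid\sigma_i}\sum_{\tau'\in S_i}\delta_{\tau\tau'}=\log d_F.
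$$
So \eqref{def L} and \eqref{faltings} give
\begin{equation}\label{sum K}
\sum_i\ol\CK_i=\bar\lambda+\frac12\log d_F.
\end{equation}

\subsubsection*{Ramified prime}

Assume $\fp\mid d_B$. Let $e$ be the ramification index of $\fp$ over $p$, and let $q=p^f=N\fp$. Choose $\Pi\in E\mathbf j\cap O_B$ such that $\Pi^2$ is a uniformizer at $\fp$. Let $\Delta_\tau$ be the divisor at $v$ of $\Pi:\CW(\tau^c)\to\CW(\tau)$. Then $\Delta_\tau+\Delta_{\tau^c}=e^{-1}\CX_v$. Put
$$
V_{i,v}=\Delta_{\tau_i}-\frac1{2e}\CX_v.
$$
Put $V_{i,v}=0$ in the split case. By Lemma \ref{constant det}, $\ol\CV_i=\sum_vV_{i,v}+\gamma_i$ for a constant $\gamma_i$.

The next lemma plays the role of Raynaud's relations \cite{Ray} for $\CA[\Pi]$, and it allows any ramification of $F$.

\begin{lem}\label{raynaud}
There is a real matrix $\Theta$, indexed by those $i$ for which $\sigma_i$ and $v$ induce $\fp$, such that
$$
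\ol\CK_i\cdot V_{i,v}\equiv0,\qquad V_{i,v}\cdot\sum_j\Theta_{ij}V_{j,v}\equiv-\frac1{2e}\CX_v\cdot\ol\CK_i.
$$
All principal minors of $\Theta$ are nonzero, and $\Theta_{ii}=(q-1)/(q+1)$.
\end{lem}

\begin{proof}
Let $C$ be a complete curve in $\CX_v$. Take a reduced curve above it in $\CU^+$; its affine rings $\ol R$ are perfect. Base change the chain $\BM^{S_1}\subset\cdots\subset\BM^{S_{g+1}}$ to $W(\ol R)$. For $\rho:O_E\to\ol\BF_p$ with kernel above $\fp$, let $N_\rho^j$ be the $\rho$-component of $\BM^{S_j}/\Pi\BM^{S_j}$.

At a geometric point, the length of $N_\rho^j$ is independent of $j$. Indeed, each step of the chain has the same colength at $\rho$ as at its conjugate $\rho^c$. Since $\BM^{S_1}=\varphi(\BM^{S_{g+1}})$, the length is independent of $\rho$ too. The lengths at $\rho$ and $\rho^c$ have sum two. So every $N_\rho^j$ is a line bundle. Let $n_\rho^j$ be its degree, normalized as a degree on $C$.

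Suppose that an embedding $\tau$ above $\sigma_j$ reduces to $\rho$. By the snake lemma, the maps $N_\rho^j\to N_\rho^{j+1}$ and $\Pi:\CW(\tau^c)\to\CW(\tau)$ have the same kernel and the same cokernel on the curve. Whether these maps are injective or zero, it follows that
$$
n_\rho^{j+1}-n_\rho^j=\Delta_\tau\cdot C.
$$
If there is no such $\tau$, the difference is zero. Moreover $n^1_{\rho^p}=p\,n_\rho^{g+1}$. Solving this cyclic system gives
$$
n_{\bar\tau_i}^{i+1}=-\sum_{\tau\notin S_{i+1},\ \bar\tau=\bar\tau_i}\Delta_\tau\cdot C-\sum_{k\ge1}p^{-k}\sum_{\bar\tau=\bar\tau_i^{p^k}}\Delta_\tau\cdot C.
$$
Here $\Delta_{\tau_j}\cdot C=V_{j,v}\cdot C=-\Delta_{\tau_j^c}\cdot C$. Define $\Theta$ by writing
$$
V_{i,v}\cdot C-2n_{\bar\tau_i}^{i+1}=\sum_j\Theta_{ij}V_{j,v}\cdot C
$$
according to this formula.

If $C\subset\Delta_{\tau_i}$, the surjection $N_{\bar\tau_i}^{i+1}\to\CW(\tau_i)$ is an isomorphism on the curve. Also $\CK_i\cdot C=(2\CW(\tau_i)-V_{i,v})\cdot C$. Hence $\CK_i+\sum_j\Theta_{ij}V_{j,v}$ is numerically trivial on $\Delta_{\tau_i}$. Conjugating all embeddings gives the same statement on $\Delta_{\tau_i^c}$ with the opposite sign. Thus
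$$
\Big(\frac1{2e}\CX_v\pm V_{i,v}\Big)\cdot\Big(\ol\CK_i\pm\sum_j\Theta_{ij}V_{j,v}\Big)\equiv0.
$$
Since $\CX_v\cdot V_{j,v}\equiv0$, the difference and the sum of these two relations are those of the lemma.

Changing a lift $\tau_i$ conjugates $\Theta$ by a diagonal matrix of signs. So, to study the minors, we may assume that each $\bar\tau_i$ is one of $\rho,\rho^p,\dots,\rho^{p^{f-1}}$. This divides the indices into $f$ blocks. Let $\mathsf S$ be the map which sums the coordinates in each block. Put $\mathsf U_{ij}=1$ if $j>i$ lies in the block of $i$, and $\mathsf U_{ij}=0$ otherwise. Since $\rho^{p^f}=\rho^c$, we have
$$
\Theta=1+2\mathsf U+2\,\mathsf S^t\Big(\sum_{k\ge1}p^{-k}\mathsf F^k\Big)\mathsf S,
$$
where $\mathsf F$ is a signed cyclic permutation matrix with $\mathsf F^f=-1$. Hence
$$
\Theta_{ii}=1+2\sum_{m\ge1}(-q)^{-m}=\frac{q-1}{q+1},\qquad x^t\Theta x=(\mathsf Sx)^t\,\frac{p+\mathsf F}{p-\mathsf F}\,(\mathsf Sx).
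$$
The middle matrix in the last expression has positive definite symmetric part, since $\mathsf F$ is orthogonal.

Suppose that $x$ is supported on a set $J$ and that $\Theta x$ vanishes on $J$. Then $x^t\Theta x=0$, so $\mathsf Sx=0$. Hence $(1+2\mathsf U)x$ vanishes on $J$, and $x=0$ because $\mathsf U$ is strictly triangular.
\end{proof}

\subsubsection*{The height}

The first relations of \eqref{KV} and of Lemma \ref{raynaud} give $\gamma_i\vol=0$. So $\gamma_i=0$.

Now evaluate a monomial $\prod\ol\CK_i^{m_i}$ of degree $g+1$ by means of \eqref{KV}. If some $m_i\ge3$, then it has the value found in Lemma \ref{expand}, because $\ol\CK_i\cdot\ol\CV_i\equiv0$. Otherwise, put $J=\{i:m_i\ne1\}$. The monomial differs from that value by
$$
\sum_v\ \prod_{m_i=2}(-V_{i,v}^2)\cdot\prod_{k\notin J}\ol\CK_k.
$$
The first product has degree $\#J+1$, and the second product kills $V_{k,v}$ for $k\notin J$.

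Fix $v$. Let $J_v\subset J$ be the set of indices which induce a prime dividing $d_B$, and assemble the matrices $\Theta$ of these primes into a block diagonal matrix. The quadrics
$$
x_i\sum_{j\in J_v}\Theta_{ij}x_j,\qquad i\in J_v,
$$
have no nonzero common zero, by the assertion on principal minors. So they form a regular sequence, and their ideal contains all forms of degree greater than $\#J_v$.

If $\#J\ge2$, the first product is thus either zero or a combination of these quadrics with coefficients of positive degree. It contributes zero, by Lemma \ref{raynaud} and the relation $\CX_v\cdot V_{j,v}\equiv0$. If $J=J_v=\{i\}$, the lemma gives
$$
-V_{i,v}^2\cdot\prod_{k\ne i}\ol\CK_k=\frac{q+1}{2e(q-1)}\,n_v\log p\cdot\vol.
$$
This monomial enters the height with the factor $1/(2\vol)$. For given $\fp$ and $v$ there are $ef$ indices $i$, and $\sum_{v\mid p}n_v=1$. With \eqref{sum K}, we conclude that
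\begin{equation}\label{formula 2}
h_\Fal(X)=h_0-\frac13\log d_F+\sum_{\fp\mid d_B}\frac{N\fp+1}{4(N\fp-1)}\log N\fp.
\end{equation}

\subsection{The constant}\label{sec constant}

Take $F=\QQ$. By \cite[Theorem 1.1]{Yu1}, the height of a compact Shimura curve, for the dualizing sheaf with the Petersson metric, is
$$
-\frac{\zeta'(-1)}{\zeta(-1)}-\frac12+\sum_{p\mid d_B}\frac{3p-1}{4(p-1)}\log p.
$$
By the explicit Kodaira--Spencer map \cite[Theorem 2.2]{Yu2}, this number is $h_\Fal(X)+\frac12\log d_B$, with the same Faltings metric as ours. Hence, as in \cite[Theorem 1.0.5]{KRY},
$$
h_\Fal(X)=-\frac{\zeta'(-1)}{\zeta(-1)}-\frac12+\sum_{p\mid d_B}\frac{p+1}{4(p-1)}\log p.
$$
Comparison with \eqref{formula 2} gives $\kappa=-1/2$.

Now \eqref{formula 1}, \eqref{formula 2} and \eqref{formula 3} are Theorems \ref{hilbert}, \ref{twisted} and \ref{quaternionic}. The remaining case $g=1$ of Theorem \ref{hilbert} is the formula of Bost and K\"uhn; in our normalization it follows from \cite[Theorem 1.1]{Yu1} and \cite[Theorem 5.3]{Yu2}.

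\end{document}
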